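\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}

\begin{document}
\title[Improved area and spectrum estimates]{Improved area and spectrum
estimates for stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the area growth and the bottom spectrum of complete stable minimal
hypersurfaces. For surfaces in a three-dimensional manifold with sectional
curvature at least $-1$, it is shown that the known growth exponent
$4/\sqrt7$ and spectral bound $4/7$ can both be lowered by an absolute
amount. This answers two questions of Munteanu, Sung and Wang. In higher
dimensions, an explicit upper bound for the bottom spectrum is derived for
hypersurfaces of dimension up to sixteen, provided the ambient curvature
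operator is bounded from below. The argument uses a Dirac equation in place
of the Green's function. It also shows that, for $n\leq17$, a complete
constant mean curvature hypersurface of finite index is compact in
$\mathbb{S}^{n+1}$, and is compact or minimal in $\mathbb{R}^{n+1}$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of a complete stable minimal
hypersurface, as measured by its area growth and its bottom spectrum, when
the ambient curvature is bounded from below. All hypersurfaces
$\Sigma^n\to M^{n+1}$ are connected, two-sided and immersed, with $n\geq2$.
A minimal hypersurface with unit normal $\nu$ and second fundamental form $h$
is stable if
\begin{equation}
\int_\Sigma Q\,\phi^2\leq\int_\Sigma|\nabla\phi|^2,\qquad
Q=|h|^2+\Ric(\nu,\nu), \label{S}
\end{equation}
for all $\phi\in C_0^\infty(\Sigma)$. Its bottom spectrum $\lambda_0(\Sigma)$
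is the largest constant $\lambda$ such that
\begin{equation}
\lambda\int_\Sigma\phi^2\leq\int_\Sigma|\nabla\phi|^2 \label{P}
\end{equation}
for all such $\phi$. We write $A(R)$ for the area of a geodesic ball $B_p(R)$
of $\Sigma$, and $S$ and $K$ for the scalar and sectional curvatures of $M$.

For surfaces, the idea of combining (\ref{S}) with the Gauss-Bonnet formula
on geodesic balls goes back to Pogorelov \cite{P}. Candel \cite{C} showed
that $\lambda_0(\Sigma)\leq\frac43$ for simply connected stable minimal
surfaces in $\mathbb{H}^3$. The best estimates known to us are the following,
where the spectral bounds are from \cite{BCC} and the area bounds from
\cite{MSW}.

\begin{theorem}[B\'erard, Castillon and Cavalcante; Munteanu, Sung and Wang]
\label{i1}
Let $\Sigma$ be a complete stable minimal surface in a three-dimensional
manifold $M$. With an absolute constant $C_1$, the following hold.
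\begin{itemize}
\item If $S\geq-6$, then $A(R)\leq C_1e^{2R}$ and $\lambda_0(\Sigma)\leq1$.
\item If $K\geq-1$, then $A(R)\leq C_1e^{\frac4{\sqrt7}R}$ and
$\lambda_0(\Sigma)\leq\frac47$.
\end{itemize}
\end{theorem}

The first case is sharp. Indeed, the metric $dt^2+e^{-4t}dx^2+e^{2t}dz^2$ on
$\mathbb{R}^3$ has $S=-6$, and the totally geodesic surface $\{z=0\}$ has
curvature $-4$ and the positive Jacobi field $e^t$. It was asked in
\cite{MSW} whether the area estimate and the bound $\frac47$ are sharp. Our
first result is that in the second case neither is.

\begin{theorem}
\label{i2}
There exist absolute constants $C$ and $\beta<\frac4{\sqrt7}$ with the
following property. If $\Sigma$ is a complete stable minimal surface in a
three-dimensional manifold with $K\geq-1$, then for all $R>0$,
\begin{equation*}
A(R)\leq C\,e^{\beta R}.
\end{equation*}
\end{theorem}

By the standard relation between volume growth and spectrum \cite{Br}, we
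obtain the following.

\begin{corollary}
\label{i3}
Under the same assumptions,
$\lambda_0(\Sigma)\leq\frac{\beta^2}4<\frac47$.
\end{corollary}

Here is the idea of the proof. Theorem \ref{i1} uses the Gauss equation but
not the Codazzi equation. We keep the nonnegative terms discarded in its
proof and show that they have a definite size near every point. If they were
small on a disk, then a limit of such disks would be a minimal surface in
$\mathbb{H}^3$ whose metric is incompatible with the Codazzi equation. Since
$M$ has no upper curvature bound, curvature estimates are not available, and
the limit has to be taken in a weak sense.

We next turn to higher dimensions, where the following is known \cite{MSW}.

\begin{theorem}[Munteanu, Sung and Wang]
\label{i4}
Let $\Sigma^n$ be a complete stable minimal hypersurface in a manifold with
$K\geq-\kappa$, where $\kappa\geq0$ and $n\leq5$. Then
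\begin{equation*}
\lambda_0(\Sigma)\leq\frac{2n(n-1)^2}{6n-n^2-1}\,\kappa.
\end{equation*}
\end{theorem}

The problem of finding a bound for $n\geq6$ was left open there. We obtain
one for $n\leq16$ in terms of the curvature operator $\mathcal{R}$ of $M$,
normalized to be the identity on the unit sphere.

\begin{theorem}
\label{i5}
Let $\Sigma^n$ be a complete stable minimal hypersurface in a manifold with
$\mathcal{R}\geq-\kappa$, where $\kappa\geq0$ and $n\leq16$. Then
\begin{equation*}
\lambda_0(\Sigma)\leq\max\left\{\frac43,\frac{4(n-1)}{17-n}\right\}
\left(\frac n4+\left\lfloor\frac{n^2}4\right\rfloor\right)\kappa.
\end{equation*}
The same bound holds if $\Sigma$ only has constant mean curvature and finite
index.
\end{theorem}

For $5\leq n\leq16$, the bound is at most $\frac{n(n^2-1)}{17-n}\kappa$. The
theorem applies to $\mathbb{H}^{n+1}$ with $\kappa=1$, and it gives
$\lambda_0(\Sigma)=0$ in $\mathbb{R}^{n+1}$. It also applies, with a
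dimensional constant $\kappa$, whenever $|K|\leq1$. For $n=4$ and $n=5$ its
constants are $\frac{20}3$ and $\frac{29}3$, compared with $\frac{72}7$ and
$40$ in Theorem \ref{i4}.

The proof also bears on do Carmo's question of whether a complete noncompact
stable hypersurface of constant mean curvature in $\mathbb{R}^{n+1}$ must be
minimal. We write $H=\mathrm{tr}\,h$.

\begin{corollary}
\label{i6}
Let $\Sigma^n$ be a complete noncompact hypersurface in $M$ with constant
mean curvature and finite index, where $n\leq17$.
\begin{itemize}
\item $M$ cannot be the round sphere $\mathbb{S}^{n+1}$.
\item If $M=\mathbb{R}^{n+1}$, then $H=0$.
\item If $M=\mathbb{H}^{n+1}$, then $H^2\leq n^2(n+1)$.
\end{itemize}
In particular, $\mathbb{S}^{n+1}$ admits no complete stable minimal
hypersurface for $n\leq17$.
\end{corollary}

For $n\leq6$ these conclusions are known, with better hyperbolic thresholds.
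We refer to Catino, Mastrolia and Roncoroni \cite{CMR}, and to Z.~Wang
\cite{W} and the references there. The proof in \cite{W} uses the stable
Bernstein theorem of Hong, Li and Wang \cite{HLW}, whose analogue is false
for $n\geq7$. Niu \cite{N} has proved the Euclidean statement in all
dimensions for properly embedded hypersurfaces. No embeddedness, properness
or bound on $h$ is assumed here.

Theorem \ref{i4} is proved by showing that a large $\lambda_0(\Sigma)$ would
make the gradient of the Green's function integrable, which is impossible
because its flux is constant. We follow this scheme, but replace the gradient
by a solution of a Dirac equation. The refined Kato inequality has the same
constant in both settings, whereas the curvature term
$\frac{n-1}n|h|^2$ drops to $\frac14|h|^2$. The condition
$\frac4{n-1}>\frac{n-1}n$ of \cite{MSW} thus becomes $\frac4{n-1}>\frac14$.
The flux comes from a harmonic section of constant length, which in
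$\mathbb{R}^{n+1}$ corresponds to the restricted parallel spinors used by
B\"ar \cite{Ba}. Spinors have also been applied to stable minimal surfaces in
$\mathbb{R}^3$, through index theory, by Stryker \cite{St}.

Some natural questions remain open. Our $\beta$ comes from a compactness
argument, and we do not determine its optimal value. We also do not know
whether a bound as in Theorem \ref{i5} holds for $n\geq17$, or whether a
lower bound on $K$ alone suffices for $n\geq6$.

Theorem \ref{i2} is proved in Section 2. Section 3, which is independent of
it, contains the proofs of Theorem \ref{i5} and Corollary \ref{i6}.

\section{Area estimates}

Throughout this section, $\Sigma$ is a complete stable minimal surface in a
three-dimensional manifold with $K\geq-1$. The letter $C$ denotes absolute
constants, and
\begin{equation*}
\beta_0=\frac4{\sqrt7}.
\end{equation*}
By stability there is a smooth $w>0$ with $q=-\Delta w/w\geq Q$ (see
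\cite{FS}; in the compact case take a first eigenfunction). For compactly
supported Lipschitz $\phi$, integration by parts gives
\begin{equation}
\int_\Sigma|\nabla\phi-\phi\nabla\ln w|^2
=\int_\Sigma\left(|\nabla\phi|^2-q\phi^2\right). \label{a1}
\end{equation}
The function $w$ lifts to the universal cover, where balls have at least as
much area. So we assume that $\Sigma$ is diffeomorphic to a plane or a sphere.

Let $R_{1212}$ be the ambient sectional curvature of $T\Sigma$, and set
\begin{equation*}
a=R_{1212}+1\geq0,\qquad b=q-|h|^2+2\geq\Ric(\nu,\nu)+2\geq0.
\end{equation*}
By the Gauss equation, the curvature $K_\Sigma$ of $\Sigma$ satisfies
\begin{equation}
K_\Sigma=a-1-\tfrac12|h|^2,\qquad q=-2K_\Sigma-4+2a+b. \label{a2}
\end{equation}
Since $q\geq-2$, Theorem \ref{i1} and (\ref{a1}) imply that for every
$x\in\Sigma$,
\begin{equation}
\mathrm{Area}\,B_x(8)\leq C,\qquad\int_{B_x(4)}|q|\leq C. \label{a3}
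\end{equation}

Fix $p\in\Sigma$ and let $r$ be the distance to $p$. Let $L(t)$ be the length
of $\partial B_p(t)$ and $N(t)$ the number of components of $\{r>t\}$. We use
Fiala's inequality in the form due to Hartman \cite{H} and Shiohama and
Tanaka \cite{ST1,ST2}, keeping the Euler characteristic as in Castillon
\cite{Ca}. It states that for almost all $t$ the closed ball of radius $t$ is
a surface with piecewise smooth boundary, and that
\begin{equation*}
L'(t)\leq2\pi\chi(B_p(t))-\int_{B_p(t)}K_\Sigma
\end{equation*}
in the sense of distributions. In a plane or a sphere,
$\chi(B_p(t))=2-N(t)$. Let $f$ be a nonincreasing $C^{1,1}$ function with
compact support in $[0,\infty)$. Multiplying by $-f'$ and integrating, we get
\begin{equation}
\int_\Sigma K_\Sigma f(r)\leq4\pi f(0)+2\pi\int_0^\infty Nf'\,dt
-\int_\Sigma f''(r). \label{F}
\end{equation}

Define
\begin{equation*}
Z=\nabla\ln w+\frac{\beta_0}2\nabla r,\qquad
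\mathcal{E}=\frac12|Z|^2+a+b.
\end{equation*}
For $R>0$ and $0<\varepsilon\leq\frac12$, let
\begin{equation}
\gamma(t)=\min\{2,\ \beta_0-\varepsilon+\varepsilon(t-R)_+\},\qquad
\phi(t)=\exp\left(-\frac12\int_0^t\gamma\right). \label{a4}
\end{equation}
Then $1\leq\gamma\leq2$, and $\gamma=2>\beta_0$ for large $t$. Hence
$\phi=\phi(r)$ belongs to $L^2(\Sigma)$ by Theorem \ref{i1}.

\begin{lemma}
\label{L1}
The function $\phi$ in (\ref{a4}) satisfies
\begin{equation*}
\int_\Sigma\mathcal{E}\phi^2+\int_0^\infty N\phi^2\,dt
\leq8\pi+8\varepsilon\int_\Sigma\phi^2.
\end{equation*}
\end{lemma}

\begin{proof}
Insert (\ref{a2}) into (\ref{a1}) and apply (\ref{F}) with $f=\phi^2$, for
which $f'=-\gamma f$ and $f''=(\gamma^2-\gamma')f$. This gives
\begin{align*}
&\int_\Sigma\left(\left|\nabla\ln w+\frac\gamma2\nabla r\right|^2+2a+b\right)
\phi^2+4\pi\int_0^\infty\gamma N\phi^2\,dt\\
&\qquad\leq8\pi+\int_\Sigma\left(4-\frac74\gamma^2+2\gamma'\right)\phi^2.
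\end{align*}
To justify this, first multiply $\phi$ by a nonincreasing cut-off function
dropping from $1$ to $0$ on $[k,k+1]$. The integrands on the left remain
nonnegative, and the error on the right is at most
$C\int_{\{r\geq k\}}\phi^2$, which tends to zero.

Now
$|\nabla\ln w+\frac\gamma2\nabla r|^2\geq\frac12|Z|^2-\frac14(\gamma-\beta_0)^2$
and $\gamma'\leq\varepsilon$, while
\begin{equation*}
4-\frac74\gamma^2+\frac14(\gamma-\beta_0)^2
=(\beta_0-\gamma)\left(2\beta_0+\frac32\gamma\right)\leq6\varepsilon.
\end{equation*}
The lemma follows.
\end{proof}

The next lemma rules out the equality case $\mathcal{E}=0$, even locally.

\begin{lemma}
\label{L2}
No nonempty open piece of a minimal surface in $\mathbb{H}^3$ carries a
smooth function $t$ with
\begin{equation*}
|\nabla t|=1,\qquad-K_\Sigma=\frac{12}7+\frac{\beta_0}4\Delta t.
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that $t$ exists. Locally the metric is
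$dt^2+J(t,\theta)^2d\theta^2$, and the equation reads
$J_{tt}=\frac{12}7J+\frac{\beta_0}4J_t$. Therefore
\begin{equation*}
J=\alpha_1(\theta)e^{\beta_0t}+\alpha_2(\theta)e^{-\frac34\beta_0t}
\end{equation*}
with smooth $\alpha_1,\alpha_2$, and
\begin{equation*}
s=\frac12|h|^2=\frac{J_{tt}}J-1
=\frac{9\alpha_1+2\alpha_2e^{-\frac74\beta_0t}}
{7\alpha_1+7\alpha_2e^{-\frac74\beta_0t}}.
\end{equation*}
This is not identically zero, so we may assume that $s>0$. By the Codazzi
equation the Hopf differential is holomorphic, and hence
$\Delta\ln s=4K_\Sigma$. For $F=\ln s$, this says
\begin{equation}
F_{tt}+\frac{J_t}JF_t
+\frac1{J^2}\left(F_{\theta\theta}-\frac{J_\theta}JF_\theta\right)+4(1+s)=0.
\label{a5}
\end{equation}
If $\alpha_1\equiv0$, then $s=\frac27$ and (\ref{a5}) fails. Otherwise fix
$\theta$ with $\alpha_1(\theta)\neq0$. By the explicit formulas, the left
side of (\ref{a5}) extends to a meromorphic function of $t\in\mathbb{C}$. It
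vanishes on an interval, hence identically. But it tends to $\frac{64}7$ as
$t\to+\infty$, a contradiction.
\end{proof}

We now make this quantitative. The limiting argument is an instance of the
weak continuity of the Gauss-Codazzi equations (compare \cite{CSW}), which we
prove directly in the form needed.

\begin{lemma}
\label{L3}
There is an absolute constant $c>0$ with the following property. If a domain
$\Omega\subset\Sigma$ is conformal to the unit disk and
$B_o(1)\subset\Omega\subset B_o(4)$ for some $o\in\Sigma$, then
\begin{equation*}
\int_{B_o(4)}\mathcal{E}\geq c.
\end{equation*}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of data $(M,\Sigma,w,p,o,\Omega)$ along which
the integral tends to zero. We suppress the index and pass to subsequences
freely. Identify $\Omega$ with the unit disk so that $o=0$ and the metric is
$e^{2u}|dz|^2$, $z=x+iy$. Let $\nabla_0$ and $\Delta_0$ be the Euclidean
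operators. By (\ref{a2}) and (\ref{a3}), both $e^{2u}$ and
$\Delta_0u=-K_\Sigma e^{2u}$ are bounded in $L^1(dx\,dy)$.

\smallskip
\noindent\emph{Step 1: bounds for the metric.}
Following Brezis and Merle \cite{BM}, put $m=\int_\Omega a\,dA\to0$ and
\begin{equation*}
u_1(z)=\frac1{2\pi}\int_\Omega\ln\frac2{|z-z'|}\,a(z')\,dA(z')\geq0.
\end{equation*}
As $K_\Sigma\leq a$, the function $u-u_1$ is subharmonic. The mean value
inequality gives $u\leq u_1+C$ for $|z|\leq\frac12$. Either $u_1=0$, or
Jensen's inequality gives
\begin{equation*}
e^{6u_1(z)}\leq\frac1m\int_\Omega
\left(\frac2{|z-z'|}\right)^{3m/\pi}a(z')\,dA(z').
\end{equation*}
So, once $m\leq\frac\pi6$,
\begin{equation}
\int_\ell e^{6u}|dz|\leq C\quad
\text{for every segment }\ell\subset\{|z|\leq\tfrac12\}. \label{a6}
\end{equation}
In particular $d(o,z)\leq C|z|^{5/6}$ there. Hence a fixed square
$V\subset\{|z|\leq\frac12\}$, centered at $0$ with sides parallel to the
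axes, lies in $B_o(\frac12)$.

For a lower bound let $\rho=e^{-u}$. Then $\int_\Omega\rho^2dA=\pi$. Also
$\Delta\ln\rho=K_\Sigma$, so $\rho\Delta\rho\geq-(2+\frac q2)\rho^2$ by
(\ref{a2}). Let $0\leq\eta\leq1$ have compact support in $B_o(1)$, with
$\eta=1$ on $B_o(\frac12)$ and $|\nabla\eta|\leq3$. By (\ref{a1}),
\begin{equation*}
\int_\Omega|\nabla(\eta\rho)|^2
=\int_\Omega\left(\rho^2|\nabla\eta|^2-\eta^2\rho\Delta\rho\right)
\leq11\pi+\frac12\int_\Omega|\nabla(\eta\rho)|^2.
\end{equation*}
The Dirichlet integral is conformally invariant, so the Poincar\'e inequality
of the unit disk yields $\int_Ve^{-2u}dx\,dy\leq C$. Thus $u$ and
$\Delta_0u$ are bounded in $L^1(V)$, and $u\to u_\infty$ in
$L^1_{\mathrm{loc}}(V)$ and almost everywhere. By (\ref{a6}),
$e^{2u_\infty}\in L^3(V)$ and $e^{2u}\to e^{2u_\infty}$ in $L^1(V)$.

\smallskip
\noindent\emph{Step 2: the limit is a minimal surface in $\mathbb{H}^3$.}
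On $TM|_\Sigma\oplus\mathbb{R}$, consider the connection
\begin{equation*}
\nabla'_X(Y,f)=\left(\nabla^M_XY+fX,\ Xf+\langle X,Y\rangle\right).
\end{equation*}
It preserves the Lorentz form $|Y|^2-f^2$. Along a curve of length $l$, its
parallel transport changes the norm $(|Y|^2+f^2)^{1/2}$ by a factor of at
most $e^l$. Its curvature is
\begin{equation*}
R'(X_1,X_2)(Y,f)=\left(R^M(X_1,X_2)Y+\langle X_2,Y\rangle X_1
-\langle X_1,Y\rangle X_2,\ 0\right).
\end{equation*}
In dimension three, $K\geq-1$ means that $\mathcal{R}+I\geq0$. This operator
has trace at most $a+b$, so $|R'|\leq C(a+b)$.

Start with the standard frame at the lower left corner of $V$. Transport it
along the left edge, and then along all horizontal segments. By (\ref{a6}),
the resulting Lorentz frame and its dual are uniformly bounded. In this frame
$\nabla'=d+E\,dy$, where $E=0$ on the left edge and
$|\partial_xE|\leq C(a+b)e^{2u}$. Consequently
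$\int\sup_x|E(x,y)|\,dy\to0$, and (\ref{a6}) gives
\begin{equation}
\int_V|E|\,(1+e^u)\,dx\,dy\to0. \label{a7}
\end{equation}

Let $\Phi,P_1,P_2:V\to\mathbb{R}^{3,1}$ be the coordinates of the sections
$(0,1)$, $(\partial_x,0)$ and $(\partial_y,0)$. Then $\Phi$ takes values in a
fixed compact subset of the hyperboloid $\mathbb{H}^3$. Moreover
$|P_i|\leq Ce^u$, and the Lorentz products are
$\langle P_i,P_j\rangle=e^{2u}\delta_{ij}$. The definition of $\nabla'$ and
the minimality of $\Sigma$ give
\begin{gather*}
\partial_x\Phi=P_1,\qquad\partial_y\Phi=P_2-E\Phi,\\
\partial_xP_1+\partial_yP_2=2e^{2u}\Phi-EP_2,\qquad
\partial_xP_2-\partial_yP_1=EP_1.
\end{gather*}
So $\Phi$ is bounded in $W^{1,1}(V)$, while $P_1-iP_2$ and
$\bar\partial(P_1-iP_2)$ are bounded in $L^1(V)$. By Rellich's theorem and
the Cauchy integral formula, $\Phi$, $P_1$ and $P_2$ converge in
$L^1_{\mathrm{loc}}$ and almost everywhere. In view of (\ref{a7}), the limit
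$\Phi_\infty:V\to\mathbb{H}^3$ satisfies
\begin{equation*}
\langle\partial_i\Phi_\infty,\partial_j\Phi_\infty\rangle
=e^{2u_\infty}\delta_{ij},\qquad
\Delta_0\Phi_\infty=2e^{2u_\infty}\Phi_\infty.
\end{equation*}
Since $e^{2u_\infty}\in L^3$, we have
$\Phi_\infty\in W^{2,3}_{\mathrm{loc}}\subset C^{1,1/3}_{\mathrm{loc}}$.
Schauder estimates then show that $\Phi_\infty$ is smooth. As $u_\infty$ is
finite almost everywhere, $\Phi_\infty$ is a minimal immersion with metric
$e^{2u_\infty}|dz|^2$ on a nonempty open set $V'\subset V$.

\smallskip
\noindent\emph{Step 3: the limit of $w$.}
Normalize $v=\ln w$ to have mean zero on $V$. Since $\int_\Omega|Z|^2\to0$,
we have $|\nabla_0v|-\frac{\beta_0}2e^u\to0$ in $L^2(V)$. By (\ref{a2}),
\begin{equation*}
\Delta_0v+|\nabla_0v|^2=-qe^{2u}=-2\Delta_0u+(4-2a-b)e^{2u}.
\end{equation*}
So $v$ is bounded in $W^{1,2}(V)$ and $\Delta_0v$ in $L^1(V)$. It follows
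that $v\to v_\infty$ in $W^{1,1}_{\mathrm{loc}}$, with almost everywhere
convergence of the gradients. Also $|\nabla_0v|^2\to\frac47e^{2u_\infty}$ in
$L^1(V)$. Thus, for the limit metric on $V'$ and its curvature $K_\infty$,
\begin{equation*}
|\nabla v_\infty|=\frac{\beta_0}2,\qquad
\Delta v_\infty+\frac47=2K_\infty+4.
\end{equation*}
In particular $v_\infty$ is smooth on $V'$. The function
$t=-2v_\infty/\beta_0$ contradicts Lemma \ref{L2}.
\end{proof}

The points to which Lemma \ref{L3} does not apply will be controlled by
$N(t)$.

\begin{proof}[Proof of Theorem \ref{i2}]
By Theorem \ref{i1}, we may assume that $\Sigma$ has diameter greater than
$8$. Then for each $x$, some component of
$\Sigma\setminus\overline{B_x(1)}$ is not contained in $B_x(4)$. Call $x$
thick if there is exactly one such component, and thin otherwise.

Let $\{x_i\}$ be a maximal set of points with mutual distances at least $8$,
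and let $\phi$ be given by (\ref{a4}). Since $|\nabla\ln\phi|\leq1$, it
follows from (\ref{a3}) that
\begin{equation}
\int_\Sigma\phi^2\leq C\sum_i\phi^2(x_i). \label{a8}
\end{equation}

Suppose that $x$ is thick, and let $U$ be the component in question. Let
$\Omega$ be the component of $\Sigma\setminus\overline U$ containing $x$.
Then $B_x(1)\subset\Omega\subset B_x(4)$. The set $\overline U$ is connected,
and it is unbounded if $\Sigma$ is a plane. So $\Omega$ is simply connected.
As it omits an open set, it is conformal to the disk. The balls $B_{x_i}(4)$
are disjoint, and Lemma \ref{L3} gives
\begin{equation}
\sum_{x_i\ \mathrm{thick}}\phi^2(x_i)\leq C\int_\Sigma\mathcal{E}\phi^2.
\label{a9}
\end{equation}

Suppose that $x_i$ is thin. Choose a component $U_i$ of
$\Sigma\setminus\overline{B_{x_i}(1)}$ that neither contains $p$ nor lies in
$B_{x_i}(4)$. Every path from $p$ to $U_i$ meets $\overline{B_{x_i}(1)}$, so
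\begin{equation}
r(y)\geq r(x_i)+d(x_i,y)-2\quad\text{for }y\in U_i. \label{a10}
\end{equation}
Let $t\in I_i=(r(x_i)+1,r(x_i)+2)$. The set $\{r>t\}$ misses
$\overline{B_{x_i}(1)}$, and it meets $U_i$ by (\ref{a10}). Hence one of its
components is contained in $U_i$.

We claim that $U_i\cap U_j=\emptyset$ if $i\neq j$ and
$I_i\cap I_j\neq\emptyset$. If not, take a path from $p$ to a point of
$U_i\cap U_j$. It meets both of the disjoint balls $\overline{B_{x_i}(1)}$
and $\overline{B_{x_j}(1)}$. Say it meets the second one last. Then
$x_j\in U_i$, and (\ref{a10}) gives $r(x_j)\geq r(x_i)+6$. This contradicts
$I_i\cap I_j\neq\emptyset$.

So each $t$ lies in at most $N(t)$ of the intervals $I_i$. Therefore
\begin{equation}
\sum_{x_i\ \mathrm{thin}}\phi^2(x_i)
\leq C\sum_{x_i\ \mathrm{thin}}\int_{I_i}\phi^2\,dt
\leq C\int_0^\infty N\phi^2\,dt. \label{a11}
\end{equation}
Combining (\ref{a8}), (\ref{a9}) and (\ref{a11}) with Lemma \ref{L1}, we find
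an absolute constant $C_2\geq1$, independent of $\varepsilon$ and $R$, such
that
\begin{equation*}
\int_\Sigma\phi^2\leq C_2\left(1+\varepsilon\int_\Sigma\phi^2\right).
\end{equation*}
Take $\varepsilon=\frac1{2C_2}$. Since $\int_\Sigma\phi^2$ is finite, it is
at most $2C_2$. On $B_p(R)$ we have
$\phi^2\geq e^{-(\beta_0-\varepsilon)R}$, and so
$A(R)\leq2C_2\,e^{(\beta_0-\varepsilon)R}$.
\end{proof}

\section{Bottom spectrum estimates}

In this section, $\Sigma^n$ is a complete hypersurface of constant mean
curvature $H$ in a manifold with $\mathcal{R}\geq k$, where $k\in\mathbb{R}$.
Set
\begin{equation*}
\mu=\begin{cases}
-\frac n4k&\text{if }k\geq0,\\[2pt]
\left(\frac n4+\lfloor\frac{n^2}4\rfloor\right)|k|&\text{if }k\leq0.
\end{cases}
\end{equation*}
Let $e_1,\dots,e_n$ be a local orthonormal frame of $\Sigma$ and
$e_{n+1}=\nu$. Lower case indices run up to $n$, and capital ones up to
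$n+1$. Our conventions are $h(X,Y)=\langle\nabla^M_XY,\nu\rangle$,
$R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and
$\mathcal{R}_{AB,CD}=\langle R^M(e_A,e_B)e_D,e_C\rangle$.

We work on the real bundle $\Lambda^*T^*\Sigma$, so no spin structure is
needed. For $X\in T\Sigma$, let
\begin{equation*}
c(X)=X^\flat\wedge{}-\iota_X,\qquad\hat c(X)=X^\flat\wedge{}+\iota_X,
\end{equation*}
and let $\hat c(\nu)$ act on $d$-forms by $(-1)^d$. The operators
$c_i=c(e_i)$ are skew with square $-1$, and the operators
$\hat c_A=\hat c(e_A)$ are symmetric with square $1$. Any two distinct ones
among these $2n+1$ operators anticommute. Viewing $h$ as an endomorphism,
define
\begin{equation*}
\widetilde\nabla_X=\nabla_X-\frac12\hat c(hX)\hat c(\nu),\qquad
D=\sum_ic_i\widetilde\nabla_{e_i}.
\end{equation*}
The term $\hat c(hX)\hat c(\nu)$ is skew and commutes with every $c_i$. So
this is a Dirac bundle in the sense of \cite[Chapter II]{LM}, and
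\begin{equation}
D^2=\widetilde\nabla^*\widetilde\nabla+W,\qquad
W=\sum_{i<j}c_ic_j\widetilde R(e_i,e_j), \label{b1}
\end{equation}
where $\widetilde R$ is the curvature of $\widetilde\nabla$. Since $\Sigma$
is complete, $D$ is essentially self-adjoint on smooth compactly supported
sections \cite{Ch}. The constant $0$-form $\mathbf1$ satisfies
\begin{equation}
D\mathbf1=-\frac12\sum_{i,j}h_{ij}\,c_i\,e_j^\flat=\frac H2\,\mathbf1.
\label{b2}
\end{equation}

We begin with a lower bound for $W$. The treatment of the ambient curvature
follows Goette and Semmelmann \cite{GS}.

\begin{lemma}
\label{L4}
We have $W\geq\frac14H^2-\frac14Q-\mu$.
\end{lemma}

\begin{proof}
From the formula for the Levi-Civita curvature on forms and the definition of
$\widetilde\nabla$,
\begin{align*}
\widetilde R(X,Y)={}&\frac14\sum_{i,j}\langle R^\Sigma(X,Y)e_i,e_j\rangle
(c_ic_j-\hat c_i\hat c_j)-\frac14[\hat c(hX),\hat c(hY)]\\
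&-\frac12\hat c\big((\nabla_Xh)Y-(\nabla_Yh)X\big)\hat c(\nu).
\end{align*}
The Gauss and Codazzi equations are
\begin{align*}
\langle R^M(X,Y)e_i,e_j\rangle&=\langle R^\Sigma(X,Y)e_i,e_j\rangle\\
&\qquad-h(Y,e_i)h(X,e_j)+h(X,e_i)h(Y,e_j),\\
\langle R^M(X,Y)e_i,\nu\rangle&=(\nabla_Xh)(Y,e_i)-(\nabla_Yh)(X,e_i).
\end{align*}
They give
\begin{equation*}
\widetilde R(X,Y)=\frac14\sum_{i,j}\langle R^\Sigma(X,Y)e_i,e_j\rangle c_ic_j
-\frac14\sum_{A,B}\langle R^M(X,Y)e_A,e_B\rangle\hat c_A\hat c_B.
\end{equation*}
As in the Lichnerowicz formula, the first sum contributes to $W$ one quarter
of the scalar curvature of $\Sigma$, which is
$2\sum_{i<j}\mathcal{R}_{ij,ij}+H^2-|h|^2$. Thus
\begin{equation}
W=\frac14\left(H^2-|h|^2\right)+\mathcal{W}(\mathcal{R}), \label{b3}
\end{equation}
where
\begin{equation*}
\mathcal{W}(\mathcal{P})=\frac12\sum_{i<j}\mathcal{P}_{ij,ij}
+\frac12\sum_{i<j}\sum_{A<B}\mathcal{P}_{ij,AB}\,c_ic_j\hat c_A\hat c_B.
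\end{equation*}

On a monomial form, $c_i\hat c_i$ equals $1$ or $-1$ according to whether
$e_i^\flat$ is a factor or not. Hence
\begin{equation*}
\mathcal{W}(I)=\frac12\sum_{i<j}(1-c_i\hat c_i\,c_j\hat c_j)
\end{equation*}
acts on $d$-forms by $d(n-d)$. In particular
$0\leq\mathcal{W}(I)\leq\lfloor n^2/4\rfloor$.

Next, write the nonnegative operator $\mathcal{P}=\mathcal{R}-kI$ as
$\sum_m\omega^m\otimes\omega^m$, and put
\begin{equation*}
U_m=\sum_{i<j}\omega^m_{ij}c_ic_j,\qquad
V_m=\sum_{A<B}\omega^m_{AB}\hat c_A\hat c_B.
\end{equation*}
These two operators are skew and commute. So $(U_m-V_m)^2\leq0$, that is,
$2U_mV_m\geq U_m^2+V_m^2$. In $\sum U_m^2$ and $\sum V_m^2$, the terms with
three distinct indices cancel in pairs, and those with four distinct indices
vanish by the first Bianchi identity. Therefore
\begin{equation*}
\sum_mU_m^2=-\sum_{i<j}\mathcal{P}_{ij,ij},\qquad
\sum_mV_m^2=-\sum_{i<j}\mathcal{P}_{ij,ij}-\left(\Ric(\nu,\nu)-nk\right).
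\end{equation*}
It follows that $\mathcal{W}(\mathcal{P})\geq-\frac14(\Ric(\nu,\nu)-nk)$.
Substituting
$\mathcal{W}(\mathcal{R})=\mathcal{W}(\mathcal{P})+k\mathcal{W}(I)$ in
(\ref{b3}) completes the proof.
\end{proof}

The next lemma rests on the well-known refined Kato inequality for Dirac
operators; see \cite{CGH}.

\begin{lemma}
\label{L5}
If $D\psi=\frac H2\psi$ on an open set, then $\rho=|\psi|$ satisfies
\begin{equation*}
\frac12\Delta\rho^2\geq\frac n{n-1}|\nabla\rho|^2
-\left(\frac Q4+\mu-\frac{H^2}{4n}\right)\rho^2
\end{equation*}
almost everywhere on that set.
\end{lemma}

\begin{proof}
Let $T_i=\widetilde\nabla_{e_i}\psi+\frac H{2n}c_i\psi$. Then
$\sum c_iT_i=0$. Since each $c_i$ is skew, we have
\begin{equation*}
|\widetilde\nabla\psi|^2=\sum_i|T_i|^2+\frac{H^2}{4n}\rho^2,\qquad
\rho\,e_i(\rho)=\langle T_i,\psi\rangle.
\end{equation*}
Where $\rho>0$, choose the frame so that $\nabla\rho$ is a multiple of $e_1$.
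Then $|\nabla\rho|\leq|T_1|$. From $c_1T_1=-\sum_{i>1}c_iT_i$ we get
$|T_1|^2\leq(n-1)\sum_{i>1}|T_i|^2$, and hence
$\sum|T_i|^2\geq\frac n{n-1}|\nabla\rho|^2$. This also holds almost
everywhere on $\{\rho=0\}$, because $\nabla\rho=0$ almost everywhere there.
Finally, (\ref{b1}) gives
\begin{equation*}
\frac12\Delta\rho^2=|\widetilde\nabla\psi|^2+\langle W\psi,\psi\rangle
-\frac{H^2}4\rho^2,
\end{equation*}
and we apply Lemma \ref{L4}.
\end{proof}

Both Theorem \ref{i5} and Corollary \ref{i6} will follow from the next
result. For $n\leq17$, let
\begin{equation*}
\vartheta=\min\left\{1,\frac4{n-1}\right\}-\frac14
=\min\left\{\frac34,\frac{17-n}{4(n-1)}\right\}\geq0.
\end{equation*}

\begin{theorem}
\label{main}
Let $n\leq17$, and suppose that $\Sigma$ has infinite volume. Assume that
(\ref{S}) and (\ref{P}), with some $\lambda\geq0$, hold for all
$\phi\in C_0^\infty(\Sigma\setminus\mathcal{K})$, where $\mathcal{K}$ is
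compact. Then
\begin{equation*}
\min\left\{\frac34\lambda,\ \vartheta\lambda+\frac{H^2}{4n}\right\}\leq\mu.
\end{equation*}
\end{theorem}

\begin{proof}
Put $\mathcal{D}=D-\frac H2$ and $\mu'=\mu-\frac{H^2}{4n}$. Suppose to the
contrary that
\begin{equation}
\frac34\lambda>\mu\qquad\text{and}\qquad\vartheta\lambda>\mu'. \label{b4}
\end{equation}

\smallskip
\noindent\emph{Step 1: a solution with nonzero flux.}
Let $\xi$ be a Lipschitz section with compact support in
$\Sigma\setminus\mathcal{K}$. By (\ref{b1}), Lemma \ref{L4}, Kato's
inequality, and (\ref{S}) applied to $|\xi|$,
\begin{equation}
\int_\Sigma|D\xi|^2\geq\frac34\int_\Sigma\big|\nabla|\xi|\big|^2
+\left(\frac{H^2}4-\mu\right)\int_\Sigma|\xi|^2. \label{b5}
\end{equation}
Together with (\ref{P}) and (\ref{b4}), this gives
$\|D\xi\|_2\geq(\frac{|H|}2+\delta)\|\xi\|_2$ for some $\delta>0$. So
$\|\mathcal{D}\xi\|_2\geq\delta\|\xi\|_2$. Using a cut-off function near
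$\mathcal{K}$, we find a compact set $\mathcal{K}'$ such that
\begin{equation*}
\|\xi\|_2\leq C\left(\|\mathcal{D}\xi\|_2+\|\xi\|_{L^2(\mathcal{K}')}\right)
\end{equation*}
for all compactly supported sections, and hence on the domain of the
self-adjoint closure of $\mathcal{D}$. By interior elliptic estimates and
Rellich's theorem, the $L^2$ kernel $\mathcal{N}$ of $\mathcal{D}$ is finite
dimensional and the range is closed (compare \cite{An}). The range is
therefore $\mathcal{N}^\perp$.

There is a smooth compactly supported section $\eta\perp\mathcal{N}$ with
\begin{equation}
\int_\Sigma\langle\eta,\mathbf1\rangle=1. \label{b6}
\end{equation}
Otherwise the functional $\eta\mapsto\int\langle\eta,\mathbf1\rangle$ would
be a linear combination of the functionals defined by a basis of
$\mathcal{N}$. This would mean $\mathbf1\in L^2$, whereas $\Sigma$ has
infinite volume. Let $\psi\in L^2$ solve $\mathcal{D}\psi=\eta$. It is smooth
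by elliptic regularity. Set $\rho=|\psi|$.

\smallskip
\noindent\emph{Step 2: the solution is integrable.}
Fix a smooth function $0\leq\phi_0\leq1$ that vanishes near
$\mathcal{K}\cup\mathrm{supp}\,\eta$ and equals $1$ outside a compact set.
Fix $p\in\Sigma$, and for $R\geq1$ let $0\leq\phi_R\leq1$ be equal to $1$ on
$B_p(R)$ and to $0$ outside $B_p(2R)$, with $|\nabla\phi_R|\leq\frac1R$. Put
$\phi=\phi_0\phi_R$. Applying (\ref{b5}) to $\phi\psi$ and letting
$R\to\infty$, we see that $\nabla\rho\in L^2(\Sigma)$.

For $\varepsilon>0$, let
\begin{equation*}
\sigma=\frac1{\max\{\rho,\varepsilon\}},\qquad f=\rho\sqrt\sigma.
\end{equation*}
Multiply the inequality of Lemma \ref{L5} by $\sigma\phi^2$ and integrate by
parts. This yields
\begin{align*}
&\int_\Sigma\left(\frac n{n-1}\sigma|\nabla\rho|^2
+\rho\langle\nabla\rho,\nabla\sigma\rangle\right)\phi^2\\
&\qquad\leq\int_\Sigma\left(\frac Q4+\mu'\right)f^2\phi^2
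+2\int_\Sigma\sigma\rho\,|\nabla\rho||\nabla\phi|.
\end{align*}
The expression in parentheses on the left equals
$\frac n{n-1}|\nabla f|^2$ on $\{\rho<\varepsilon\}$. On
$\{\rho>\varepsilon\}$ it equals
\begin{equation*}
\frac1{n-1}\frac{|\nabla\rho|^2}\rho=\frac4{n-1}|\nabla f|^2.
\end{equation*}
So it is at least $(\vartheta+\frac14)|\nabla f|^2$ almost everywhere. Also
$\sigma\rho|\nabla\rho|\leq2f|\nabla f|$. Hence
\begin{align*}
\left(\vartheta+\frac14\right)\int_\Sigma|\nabla(f\phi)|^2
\leq{}&\int_\Sigma\left(\frac Q4+\mu'\right)f^2\phi^2\\
&+6\int_\Sigma\left(f|\nabla f||\nabla\phi|+f^2|\nabla\phi|^2\right).
\end{align*}
Apply (\ref{S}) and (\ref{P}) to $f\phi$. Since $\vartheta\geq0$, we arrive at
\begin{equation}
(\vartheta\lambda-\mu')\int_\Sigma f^2\phi^2
\leq6\int_\Sigma\left(f|\nabla f||\nabla\phi|+f^2|\nabla\phi|^2\right).
\label{b7}
\end{equation}

For fixed $\varepsilon$, the functions $f\leq\rho/\sqrt\varepsilon$ and
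$|\nabla f|\leq|\nabla\rho|/\sqrt\varepsilon$ are in $L^2$. So the
contribution of $\nabla\phi_R$ to (\ref{b7}) tends to zero as $R\to\infty$.
On the other hand, $f^2\leq\rho$ and $f|\nabla f|\leq|\nabla\rho|$, and
$\nabla\phi_0$ has compact support. So the contribution of $\nabla\phi_0$ is
bounded independently of $\varepsilon$. By (\ref{b4}),
$\int_\Sigma f^2\phi_0^2$ is bounded independently of $\varepsilon$. As
$f^2$ increases to $\rho$ when $\varepsilon\to0$, we conclude that
\begin{equation*}
\int_\Sigma|\psi|<\infty.
\end{equation*}

\smallskip
\noindent\emph{Step 3: the contradiction.}
By (\ref{b2}), $\mathcal{D}(\phi_R\mathbf1)=c(\nabla\phi_R)\mathbf1$. For
large $R$, it follows from (\ref{b6}) that
\begin{equation*}
1=\int_\Sigma\langle\mathcal{D}\psi,\phi_R\mathbf1\rangle
=\int_\Sigma\langle\psi,c(\nabla\phi_R)\mathbf1\rangle
\leq\frac1R\int_\Sigma|\psi|.
\end{equation*}
This is impossible as $R\to\infty$.
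\end{proof}

To finish, recall that finite index implies (\ref{S}) outside a compact set
\cite{FC}.

\begin{proof}[Proof of Theorem \ref{i5}]
We may assume that $\lambda_0(\Sigma)>0$. Then $\Sigma$ has infinite volume,
as one sees by taking $\phi=\phi_R$ in (\ref{P}). Apply Theorem \ref{main}
with $k=-\kappa$ and $\lambda=\lambda_0(\Sigma)$. For $n\leq16$ we have
$0<\vartheta\leq\frac34$, so $\lambda_0(\Sigma)\leq\mu/\vartheta$. This is
the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{i6}]
A complete noncompact hypersurface of constant mean curvature in a simply
connected space form has infinite volume; see \cite{Fr} or \cite{W}. So
Theorem \ref{main} applies. In curvature $k$ we have
$Q\geq\frac{H^2}n+nk$, and we may take $\lambda=\frac{H^2}n+nk$ whenever this
is nonnegative.

In $\mathbb{S}^{n+1}$ we have $\mu<0$, which contradicts Theorem \ref{main}.
In $\mathbb{R}^{n+1}$ we have $\mu=0$, and the theorem forces $H=0$. In
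$\mathbb{H}^{n+1}$ we have $\mu\leq\frac{n(n+1)}4$. If $H^2>n^2(n+1)$, then
$\frac{H^2}{4n}>\mu$ and $\frac34\lambda>\frac34n^2>\mu$, again a
contradiction.

Finally, a compact minimal hypersurface of $\mathbb{S}^{n+1}$ violates
(\ref{S}) with $\phi=1$. This gives the last assertion.
\end{proof}

\end{document}
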